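\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Ro}{\mathring R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Infinitely many exotic expanding gradient Ricci solitons with the same cone at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth cone over $\mathbb S^3$ that is the asymptotic cone of infinitely many complete expanding gradient Ricci solitons which are pairwise homeomorphic and pairwise non-diffeomorphic. We also show that the Ricci flow can come out of one metric on $\mathbb S^4$, smooth except at one conical point, on infinitely many exotic K3 surfaces.
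\end{abstract}

\section{Introduction}

This paper asks how much of an expanding Ricci soliton can be read from its structure at infinity.

\begin{defn}
A complete \textbf{expanding gradient Ricci soliton} (EGS) is a complete manifold $(\Omega,g)$ with a function $f$ such that $\Ric+g/2=\Hess f$. It is \textbf{asymptotic to the cone} $C(N,\gamma)$, with metric $g_C=dr^2+r^2\gamma$, if the complement of a compact set can be identified with $(r_0,+\infty)\times N$ so that $|\nabla^m(g-g_C)|=O(r^{-2-m})$ for all $m\ge0$.
\end{defn}

Chen and Deruelle \cite{CD} proved, with no curvature sign assumption, that an EGS of finite asymptotic curvature ratio $A(g)=\limsup r^2|\Rm|$ has a cone structure at infinity. The associated Ricci flow comes out of the cone, so such solitons are the models for restarting the flow at a conical singularity. One wants to know to what extent the cone determines the soliton.

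It does so among solitons with nonnegative curvature operator \cite{Der}, and among K\"ahler solitons \cite{CDS}. For four-dimensional cones of nonnegative scalar curvature, Bamler and Chen \cite{BC} count solitons by a degree. In general uniqueness fails. Angenent and Knopf \cite{AK} found cones of dimension at least five with arbitrarily many solitons. In dimension four, see \cite{NW,Raj} for solitons on $\mathbb S^2\times\R^2$ and $\mathbb S^1\times\R^3$, and \cite{DOS} for nonuniqueness of the flow caused by instability. Kim and Ozuch \cite{KO} obtain exotic manifolds from singularities of the Ricci flow, by varying the initial metric. For conformally compact Einstein metrics, Anderson \cite{And} and Craig \cite{Cra} found infinitely many fillings of one conformal class by Dehn filling.

We show that a cone and a homeomorphism type together do not determine the smooth structure, even up to finitely many choices. Let $Z$ be a compact space that is a Riemannian manifold outside a point $o$, and is isometric to a cone near $o$. We say that a Ricci flow $(M,g(t))_{t\in(0,t_0]}$ on a closed manifold \textbf{comes out of} $Z$ if, as $t\to0$, it converges to $Z$ in the Gromov--Hausdorff sense and, up to diffeomorphisms, smoothly on compact subsets of $Z\setminus\{o\}$. Sectional curvature is denoted by $K$.

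\begin{theo}[Exotic solitons]\label{exotic}
For $p\ge1$ odd, let $E_p$ be the logarithmic transform of multiplicity $p$ of an elliptic K3 surface. There is a smooth metric $\gamma$ on $\mathbb S^3$ with the following properties.

1) Each $E_p\setminus\{\mathrm{pt}\}$ carries an EGS asymptotic to $C(\mathbb S^3,\gamma)$, with $|K|\le1$. These manifolds are pairwise homeomorphic and pairwise non-diffeomorphic.

2) There is a metric on $\mathbb S^4$, smooth outside one point and isometric to $C(\mathbb S^3,\gamma)$ near it, out of which comes a Ricci flow on every $E_p$, with $|K|\le1/t$.
\end{theo}

This is a case of a general statement about surgery. Let $\mathcal T$ be a torus with trivial normal bundle in a $4$-manifold $M$. The boundary of its tubular neighbourhood is a $3$-torus $T^3$. A \textbf{slope} is a primitive class $\sigma\in H_1(T^3;\mathbb Z)$, up to sign. The manifold $M_\sigma$ is obtained by regluing $T^2\times D^2$ so that $\partial D^2$ represents $\sigma$.

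\begin{theo}[Torus surgeries are invisible at infinity]\label{main}
Let $M^4$ be closed, connected and oriented, and let $\mathcal T$ be as above. There are a wedge of circles $\Gamma\subset M\setminus\mathcal T$, with regular neighbourhood $U$, a metric $\gamma$ on $N=\partial U$, and a metric on $Z=U/\partial U$ that is conical with link $(N,\gamma)$ near the collapsed point, such that for \textbf{every} slope $\sigma$:

1) $M_\sigma\setminus\Gamma$ carries an EGS asymptotic to $C(N,\gamma)$, with $|K|\le1$;

2) $M_\sigma$ carries a Ricci flow coming out of $Z$, with $|K|\le1/t$.

If the exterior of $\mathcal T$ is built from one $0$-handle and $2$-handles, then $\Gamma$ can be taken to be a point.
\end{theo}

\begin{rk}
The solitons of theorem \ref{exotic} have the same asymptotic curvature ratio, the same asymptotic volume ratio and a common curvature bound. Hence no smooth finiteness theorem holds in terms of these quantities.
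\end{rk}

\begin{rk}
Our cones have negative scalar curvature. The theorems therefore say nothing about the cones formed at finite-time singularities of closed Ricci flows, whose scalar curvature is nonnegative.
\end{rk}

\begin{rk}
Several ingredients are borrowed. Filling a cusp by a toral black hole is due to Anderson \cite{And}, and the treatment of the bounded deformations of a cusp is inspired by Bamler \cite{Bam}. The attachment of $1$-handles follows Mazzeo and Pacard \cite{MP}. Weights of the form $\rho^s$ come from Graham and Lee \cite{GL}, and the integral inequality in lemma \ref{liouville} is Koiso's \cite{Koi}. The soliton of lemma \ref{cuspsol} is the four-dimensional version of one found by Ramos \cite{Ram}. Starting a closed flow by gluing in a soliton goes back to Gianniotis and Schulze \cite{GS}. The facts we need about these objects are proved below.
\end{rk}

\textbf{Organization}. Section 2 describes the model spaces. In section 3 we build approximate solitons with a common cone, for finitely many slopes at a time and for a cusp. Section 4 contains the perturbation theory. In section 5 we prove theorem \ref{main}: an exact soliton with a cusp takes care of all long slopes at once. Section 6 deduces theorem \ref{exotic}.

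\section{Geometry of the model spaces}

We work with the equation
\begin{equation}\label{sol}
\Ric+3g=\tfrac12\mathrm L_Yg,
\end{equation}
where $\mathrm L$ is the Lie derivative. Multiplying $g$ by $6$ restores the normalization of the introduction, and does not change a cone. We fix
\[
s=8/5,\qquad\text{so that}\quad 3/2<s<2\quad\text{and}\quad s(3-s)=2.24.
\]
Let $\Ro$ be the action of the curvature on symmetric $2$-tensors, with $\Ro g=\Ric$, and let $\nu$ be its largest eigenvalue. The Lichnerowicz Laplacian is $\Delta_Lh=\Delta h+2\Ro h-\Ric\circ h-h\circ\Ric$. Suppose that the curvature operator is diagonal in an orthonormal frame, with sectional curvatures $K_{ij}$. Then $\Ro$ acts on diagonal tensors by the matrix $(K_{ij})$, and multiplies the $(i,j)$ off-diagonal entry by $-K_{ij}$.

\subsection{Black holes}

For $\kappa\in[-1,1/4]$, let $(S_\kappa,b_\kappa)$ be the simply connected surface of curvature $\kappa$, and set
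\[
q_\kappa=\frac{1+\sqrt{1-3\kappa}}3,\qquad m=q_\kappa^3+\kappa q_\kappa,\qquad F(q)=q^2+\kappa-\frac mq.
\]
Then $F(q_\kappa)=0$ and $F'(q_\kappa)=2$. So, for $q\ge q_\kappa$ and $\theta\in\R/2\pi\mathbb Z$,
\[
\frac{dq^2}F+F\,d\theta^2+q^2b_\kappa=d\xi^2+a(\xi,\kappa)^2d\theta^2+q(\xi,\kappa)^2b_\kappa
\]
is a smooth metric on $\R^2\times S_\kappa$. Here $\xi$ is the distance to $\{0\}\times S_\kappa$. We call this manifold $B_\kappa$. With $\mu=m/q^3$, its curvature operator is diagonal, and
\[
K_{12}=K_{34}=-1+\mu,\qquad K_{13}=K_{14}=K_{23}=K_{24}=-1-\mu/2.
\]
In particular $\Ric=-3g$. The space $B_{-1}$ is hyperbolic, with $a=\sinh\xi$ and $q=\cosh\xi$.

With $\rho=e^{-\xi}$, the metric takes the form $\rho^{-2}(d\rho^2+\gamma_\rho)$. The family $\gamma_\rho$ is smooth in $(\rho,\kappa)$ up to $\rho=0$. At $\rho=0$ it is conformal to $d\theta^2+b_\kappa$ and $\partial_\rho\gamma_\rho=0$.

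Now let $\kappa\in[-1,0]$. Then $0\le\mu\le1$, $F\le q^2$ and $F'\ge2q$. Therefore $-3/2\le K\le0$, and
\begin{equation}\label{bh}
\nu=1+2\mu,\qquad 1-\mu\ge\frac{|\kappa|}{q_\kappa^2},\qquad
\frac{\Delta q^{-s}}{q^{-s}}=-s\Big(\frac{F'}q+(1-s)\frac F{q^2}\Big)\le-s(3-s).
\end{equation}

\begin{lemma}[Liouville property]\label{liouville}
Let $\kappa\in[-1,0]$. If $h(\tau)$, $\tau\le0$, solves $\partial_\tau h=\Delta h+2\Ro h$ on $B_\kappa$ and $|h|\le Cq^{-s}$, then $h=0$.
\end{lemma}

\begin{proof}
For $h$ with compact support, set $\mathcal Q(h)=\int|\nabla h|^2-2\langle\Ro h,h\rangle$. Integration by parts gives
\[
0\le\tfrac12\int|\nabla_ih_{jk}-\nabla_jh_{ik}|^2+\int|\mathrm{div}\,h|^2=\int|\nabla h|^2-3|h|^2-\langle\Ro h,h\rangle.
\]
Hence $\mathcal Q(h)\ge\int2(1-\mu)|h|^2$. We claim that there are $c>0$ and $\beta>\sqrt{|\kappa|}/2$ such that
\begin{equation}\label{gap}
\mathcal Q(h)\ge\int(c+\beta^2q^{-2})|h|^2.
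\end{equation}
If $\kappa<0$, this follows from \eqref{bh} with $\beta^2=|\kappa|$. If $\kappa=0$, then $1-\mu$ vanishes only at $\xi=0$. The Poincar\'e inequality in the $\R^2$ factor gives
\[
\int_{\xi\le\varepsilon}|h|^2\le C\varepsilon^2\int|\nabla h|^2+C\int_{\varepsilon\le\xi\le2\varepsilon}|h|^2.
\]
Also $\int|\nabla h|^2\le\mathcal Q(h)+6\int|h|^2$. Taking $\varepsilon$ small, we get $\int|h|^2\le C\mathcal Q(h)$, and \eqref{gap} holds with $\beta$ small.

Let $\eta=e^{-\beta d}$, where $d$ is the distance to a point of $S_\kappa$. The volume form is $q^2dq\,d\theta\,dA$. Since $s>3/2$ and $2\beta>\sqrt{|\kappa|}$, the energy $I(\tau)=\int\eta^2|h(\tau)|^2$ is bounded. For a compactly supported Lipschitz function $\zeta$,
\[
\tfrac12\frac d{d\tau}\int\zeta^2|h|^2=-\mathcal Q(\zeta h)+\int|\nabla\zeta|^2|h|^2.
\]
Take for $\zeta$ the product of $\eta$ with cut-offs in $d/n$ and $q/n$, apply \eqref{gap}, and let $n\to+\infty$. As $|\nabla\eta|=\beta\eta/q$, dominated convergence shows that $e^{2c\tau}I(\tau)$ is nonincreasing. It tends to $0$ at $-\infty$, so $I=0$.
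\end{proof}

Let $\gamma$ be a flat metric on $T^3$, and let $\sigma$ be a slope of length $2\pi\lambda$. Then $(T^3,\lambda^{-2}\gamma)$ is the quotient of $(\mathbb S^1\times\R^2,d\theta^2+b_0)$ by a group $\mathbb Z^2$ of translations, where $\mathbb S^1$ represents $\sigma$. The action extends to a free action on $B_0$. The quotient $B(\gamma,\sigma)$ is the Dehn filling of slope $\sigma$. With $q=\lambda e^z$, its metric is
\begin{equation}\label{toral}
dz^2+e^{2z}\gamma+O(q^{-3})\qquad\text{as }q\to+\infty.
\end{equation}
The error estimate holds with all derivatives, uniformly in $\gamma$ and $\sigma$.

\subsection{From a hyperbolic end to a conical end}

\begin{lemma}[Cusp soliton]\label{cuspsol}
There are positive functions $\psi,v$ on $\R$ such that $g=dz^2+\psi^2\gamma$ and $Y=v\partial_z$ solve \eqref{sol} for every flat $3$-dimensional metric $\gamma$. They have the following properties.

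1) $(e^{-z}\psi,v)\to(1,0)$ with all derivatives as $z\to-\infty$.

2) With $u=\psi'/\psi$, we have $-1<K<0$, $\nu=u^2<1$, and $(\Delta+Y)\psi^{-s}=(s^2u^2-3s)\psi^{-s}$.

3) There are $c>0$ and a coordinate $r$, with $Y=3r\partial_r$, in which $g-(dr^2+c^2r^2\gamma)=O(r^{-2})$ as $r\to+\infty$. Each derivative gains a factor $r^{-1}$.
\end{lemma}

\begin{proof}
Put $k=\psi''/\psi=u'+u^2$. The sectional curvatures are $-k$ and $-u^2$, and \eqref{sol} reads
\[
k+2u^2+uv=3,\qquad v'=3-3k.
\]
This is the planar system $u'=3-3u^2-uv$, $v'=6u^2+3uv-6$. The point $(1,0)$ is a saddle. We take the branch of its unstable curve along which $v>0$ and $u'<0$ initially. This gives 1), after normalizing $\psi$.

The function $u$ stays positive, because $u'=3$ where $u=0$. At a first zero of $u'$ we would have $u''=-3u(1-u^2)<0$, which is impossible. Moreover
\begin{equation}\label{kode}
k'+(2u+v)k=2u^3,
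\end{equation}
so $k$ stays positive. Thus $0<k<u^2<1$ and the solution is global. The eigenvalues of $\Ro$ are $u^2$, $k$ and $-u^2\pm\sqrt{u^4+3k^2}$, so $\nu=u^2$. The last identity in 2) follows from $u'+3u^2+uv=3$.

Since $3(1-u^2)<v'<3$ and $u$ decreases, $v$ grows linearly and $u<3/v=O(z^{-1})$. Differentiating \eqref{kode} and $u'=k-u^2$, we get by induction $k^{(i)}=O(z^{-4-i})$ and $u^{(i)}=O(z^{-1-i})$. Hence, for some $z_*$,
\[
v=3(z-z_*)+O(z^{-3}),\qquad u=(z-z_*)^{-1}+O(z^{-3}),
\]
and these expansions can be differentiated. Integrating $\psi'/\psi=u$ and $r'/r=3/v$, with $r/z\to1$, gives 3).
\end{proof}

\section{Approximate solitons}

Let $M$ and $\mathcal T$ be as in theorem \ref{main}. Choose a handle decomposition of the exterior of $\mathcal T$, relative to $T^3$, with no $0$-handle and one $4$-handle. The $3$-handles and the $4$-handle form a regular neighbourhood $U$ of a wedge of circles $\Gamma$. If the exterior is built from a $0$-handle and $2$-handles, we turn that decomposition upside down, and $\Gamma$ is a point.

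Thus $\Omega_\sigma=M_\sigma\setminus\Gamma$ is the interior of the manifold obtained from the Dehn filling of slope $\sigma$ by attaching $1$-handles and $2$-handles along $T^3$. The attaching data do not depend on $\sigma$. Attaching the same handles to $T^3\times(-\infty,1]$ defines $\Omega_\infty$. We fix a flat metric $\gamma_0$ on $T^3$.

\subsection{Attaching handles}

A \textbf{filling} of a closed $3$-manifold $(N,\gamma)$ is a complete $4$-manifold $(\Omega,g)$, with a smooth weight $\varphi>0$, of the following kind. It has a smoothly conformally compact end with conformal infinity $(N,[\gamma])$. If $\rho$ is a defining function, $\varphi/\rho^s$ extends smoothly and positively to $N$. There is at most one other end, the \textbf{cusp} $T^3\times(-\infty,0]$, on which $g=dz^2+e^{2z}\gamma_0$ and $\varphi=e^{-sz}$.

We say that $(g_j,\varphi_j)$ \textbf{converges to $B_\kappa$ near $x_j$} if the following holds. There are pointed immersions of an exhaustion of $B_\kappa$ by which $g_j$ and $\varphi_j/\varphi_j(x_j)$ pull back to sequences converging smoothly to the metric of $B_\kappa$ and to a multiple of $q^{-s}$. We always require $\kappa\in[-1,0]$ here.

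\begin{defn}
A sequence of fillings $(g_j,\varphi_j)$ is \textbf{admissible} if:

(a) $\Rm$ and $d\log\varphi_j$ are uniformly bounded, as is each of their derivatives, and $\varphi_j$ is uniformly bounded outside the cusp;

(b) $\varphi_j^{-1}|\nabla^i(\Ric+3g_j)|\to0$ uniformly, for each $i\ge0$;

(c) $\Delta\varphi_j\le(-s(3-s)+o(1))\varphi_j$ uniformly;

(d) every sequence of points $x_j$ has a subsequence along which either the sectional curvatures at $x_j$ tend to $-1$, or $(g_j,\varphi_j)$ converges to some $B_\kappa$ near $x_j$.
\end{defn}

\begin{prop}[Common conformal infinity]\label{handles}
There are metrics $\gamma_j$ on $N=\partial U$ such that, for each slope $\sigma$ and for $\sigma=\infty$, the manifold $\Omega_\sigma$ carries an admissible sequence of fillings of $(N,\gamma_j)$, defined for $j$ large.
\end{prop}

\begin{proof}
We first recall a standard computation. If $g=\rho^{-2}(d\rho^2+\gamma_\rho)$, the components of $\Ric+3g$ are smooth expressions in the $2$-jet of $\gamma_\rho$, plus the terms
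\begin{equation}\label{sing}
\rho^{-1}\Big(\partial_\rho\gamma_\rho+\tfrac12\tr(\partial_\rho\gamma_\rho)\,(d\rho^2+\gamma_\rho)\Big).
\end{equation}
So $|\Ric+3g|=o(\rho)$ if and only if $\partial_\rho\gamma_\rho=0$ at $\rho=0$. In that case $|\Ric+3g|=O(\rho^2)$ with all derivatives. If moreover $\gamma_\rho$ is $\eta$-close, in a sufficiently high $C^i$ norm, to a family giving an Einstein metric, then the bound is $O(\eta\rho^2)$.

We argue by induction on the handles. We start from constant sequences of fillings of $(T^3,\gamma_0)$. These are $B(\gamma_0,\sigma)$ with weight $q^{-s}$, and $(T^3\times\R,dz^2+e^{2z}\gamma_0)$ with weight $e^{-sz}$. They are admissible by \eqref{bh}.

Enumerate the slopes. At stage $j$ we treat only $\infty$ and the first $j$ slopes, and we use the same parameters for these finitely many fillings. Each parameter is chosen after the previous ones, so that the new errors in (b) and (c) are at most $1/j$, with $j$ derivatives. All changes are made near conformal infinity, at distance at least $j$ from the cusp and from the compact set where $|K+1|\ge1/j$ for some plane. Let $\gamma$ be the current boundary metric, and let $S$ be the framed attaching sphere of the next handle.

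\textbf{Step 1: normal form.} Using the geodesic defining function of $\gamma$ \cite{GL}, write $g=\rho^{-2}(d\rho^2+\gamma_\rho)$ near the boundary. By (b) and \eqref{sing}, $\gamma_\rho=\gamma+O(\rho^2)$. Write $\varphi=\rho^se^{\phi}$, and cut $\phi$ off over a long interval of very negative values of $\log\rho$. Still closer to the boundary, cut off $\gamma_\rho-\gamma$. In these regions $|\Ric+3g|/\varphi=O(\rho^{2-s})$, and (c) is perturbed arbitrarily little. So we may assume that near the boundary
\begin{equation}\label{normal}
g=\rho^{-2}(d\rho^2+\gamma),\qquad\varphi=\rho^s.
\end{equation}

\textbf{Step 2: a hyperbolic neighbourhood of $S$.} Take Fermi coordinates adapted to the framing, with normal coordinate $y$. Then $\gamma=\gamma_\flat+O(|y|)$. Here $\gamma_\flat=|dy|^2$ if $S$ is a pair of points, and $\gamma_\flat=dx^2+|dy|^2$ if $S$ is a circle. The metric $g_\flat=\rho^{-2}(d\rho^2+\gamma_\flat)$ is hyperbolic. Put $D=(\rho^2+|y|^2)^{1/2}$, so that $D/\rho$ is the hyperbolic cosine of the distance to $\{y=0\}$. For $g_\flat$ one has
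\[
\Delta\rho^s=-s(3-s)\rho^s,\qquad\Delta(\rho/D)^s\le-s(3-s)(\rho/D)^s.
\]
Let $\chi$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Choose $D_0$ small, then $\varepsilon\ll D_0^s$, then $\delta\ll\varepsilon$. On $\{D\le2D_0\}$, replace $g$ and $\varphi$ by
\[
g+\chi(D/\delta)(g_\flat-g),\qquad(1-\chi(D/\delta))\rho^s+\varepsilon\chi(D/D_0)(\rho/D)^s.
\]
The new metric is $O(D_0)$-close to $g_\flat$ on this set. Each cut-off in the weight acts where its term is negligible compared with the other term. So (c) persists.

For $D\ge2\delta$, the metric is unchanged and the weight has not decreased. For $\delta\le D\le2\delta$, rescale the coordinates by $1/\delta$ and note that $D$ is even in $\rho$. By \eqref{sing}, $|\Ric+3g|=O(\delta(\rho/\delta)^2)$, which is $O(\delta/\varepsilon)$ times the weight. For $D\le\delta$, the metric is $g_\flat$ and the weight is $\varepsilon(\rho/D)^s$. The new conformal infinity depends only on $\gamma$ and $\delta$.

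\textbf{Step 3: $1$-handles.} Remove the two half-balls $\{D\le\delta/4\}$. Identify the two shells $\{\delta/4<D<\delta\}$ by the inversion $D\mapsto\delta^2/(4D)$. This is an isometry and it preserves the weight.

\textbf{Step 4: $2$-handles.} With $\zeta=-\log D$, the region $\{D\le\delta\}$ has metric and weight
\[
d\xi^2+\sinh^2\xi\,d\theta^2+\cosh^2\xi\,(d\zeta^2+e^{2\zeta}dx^2),\qquad\varepsilon\cosh^{-s}\xi.
\]
We replace the base by a disc $(\Sigma,b)$ that agrees with it near $\zeta=-\log\delta$. Take $b=d\zeta^2+\beta(\zeta)^2dx^2$, where $p=\beta'/\beta$ equals $1$ on a very long interval and then decreases very slowly to $0$. The curvature is $-(p'+p^2)$. The surface ends in a flat cylinder of very large circumference, which we close by a dilated copy of a fixed smooth cap. The curvature $K_b$ then lies in $[-1,\eta]$, and any given number of its derivatives are at most $\eta$, where $\eta\ll\varepsilon$ is as small as we wish.

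On $\R^2\times\Sigma$ we use the metric and the weight
\[
d\xi^2+a(\xi,K_b)^2d\theta^2+q(\xi,K_b)^2b,\qquad\varepsilon\,q(\xi,K_b)^{-s}.
\]
They agree with the previous ones where $K_b=-1$, and the gluing attaches the required $2$-handle. The conformal infinity of the new piece is $[d\theta^2+b]$, which is the same for all fillings.

Work in normal coordinates on a unit disc of $\Sigma$, and let $\kappa$ be the value of $K_b$ at its centre. The metric is $O(\eta)$-close to that of $B_\kappa$, also after compactification by $\rho=e^{-\xi}$. By \eqref{sing}, $|\Ric+3g|=O(\eta e^{-2\xi})$, which gives (b). Properties (a) and (c) follow from this closeness and \eqref{bh}.

Finally, consider points $x_j$ of this piece at which the curvature stays away from the constant $-1$. Then $\xi(x_j)$ is bounded and $K_b(x_j)$ stays away from $-1$. Hence the distance to $\partial\Sigma$ tends to infinity. The exponential maps of $\Sigma$ give the immersions required in (d).
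\end{proof}

\subsection{The conical end}\label{cap}

Put the fillings of proposition \ref{handles} in the form \eqref{normal}, and let $z=-\log\rho$ near the boundary. At stage $j$, choose $z_1$ large and then $z_2$ much larger, the same for all fillings under consideration. Define
\[
\bar g=dz^2+\Psi^2\gamma_j,\qquad X=V\partial_z,\qquad\varphi=\Psi^{-s}.
\]
Here $(\Psi,V)=(e^z,0)$ for $z\le z_1$, and $(\Psi,V)=(e^{z_2}\psi(z-z_2),v(z-z_2))$ for $z\ge z_1+1$. In between we interpolate with a fixed cut-off, keeping $V>0$ for $z>z_1$. On the rest of $\Omega_\sigma$, the metric and the weight are unchanged and $X=0$.

By lemma \ref{cuspsol}, the interpolation error tends to $0$ as $z_2\to+\infty$. For $z\ge z_1+1$ we have exactly
\[
\Ric(\bar g)+3\bar g-\tfrac12\mathrm L_X\bar g=\Ric(\gamma_j).
\]
This tensor is invariant under $X$. Its norm is $O(\Psi^{-2})$, hence at most $C_je^{-(2-s)z_1}\varphi$, and likewise for its derivatives. The curvature differs from that of the cusp soliton by $O(\Psi^{-2})$. So in this region
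\begin{equation}\label{capbar}
(\Delta+X)\varphi+2\nu\varphi\le(-0.24+o(1))\varphi.
\end{equation}
On all of $\Omega_\sigma$, by (c), (d) and lemma \ref{cuspsol},
\begin{equation}\label{global}
(\Delta+X)\varphi\le(-2.24+o(1))\varphi,\qquad-\tfrac32-o(1)\le\mathcal R\le o(1),
\end{equation}
where $\mathcal R$ is the curvature operator, with eigenvalues normalized as sectional curvatures.

The set $\{X\ne0\}$ is $(0,+\infty)\times N$, with a coordinate $r$ such that $X=3r\partial_r$. At infinity $\bar g=g_C+O(r^{-2})$ with derivatives, where
\begin{equation}\label{cone}
g_C=dr^2+c^2e^{2z_2}r^2\gamma_j.
\end{equation}
This cone depends on $j$ but not on $\sigma$. It has negative scalar curvature, since $z_2$ is large.

\section{Perturbation theory}

A sequence of families of complete metrics $\bar g_j(\tau)$ and weights $\varphi_j(\tau)$, $\tau\le0$, is a \textbf{background} if:

(B1) $\Rm$, $\partial_\tau\bar g$, $d\log\varphi$ and $\partial_\tau\log\varphi$ are uniformly bounded, as is each of their space-time derivatives;

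(B2) $\cE=\partial_\tau\bar g+2\Ric+6\bar g$ tends to $0$ uniformly;

(B3) every sequence of space-time points has a subsequence along which one of two things happens. Either $(\Delta-\partial_\tau)\varphi+2\nu\varphi\le-\varphi/5$ at these points, or near these points the families are independent of $\tau$ and converge to some $B_\kappa$.

The space $C^{i,\alpha}_\varphi$ is defined by taking parabolic H\"older norms on backward cylinders of a fixed small size, dividing by the value of $\varphi$ at the centre, and taking the supremum. The norms are computed after pulling back by the exponential map. Hence Schauder estimates hold uniformly, with no bound on the injectivity radius. The unweighted space is $C^{i,\alpha}_1$.

For $g=\bar g+h$, let $W^k=g^{ab}(\Gamma(g)-\Gamma(\bar g))^k_{ab}$ be the DeTurck field. Then
\[
\cP(h):=\partial_\tau g+2\Ric(g)+6g-\mathrm L_Wg=\cE+\cL h+\mathcal N(h),\qquad\cL=\partial_\tau-\Delta_L+6.
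\]
Here $\mathcal N(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, with coefficients smooth in $h$.

\begin{prop}[Linear estimate]\label{linear}
On a background, for $j$ large, $\cL:C^{2,\alpha}_\varphi\to C^{0,\alpha}_\varphi$ is an isomorphism, and its inverse is bounded independently of $j$.
\end{prop}

\begin{proof}
We first show that $\|h\|\le C\|\cL h\|$. If this fails, the Schauder estimates give a subsequence of tensors $h_j$, bounded in $C^{2,\alpha}_\varphi$, with $\sup|h_j|/\varphi_j=1$ and $\|\cL h_j\|\to0$. Choose points at which $|h_j|/\varphi_j\to1$. Divide $h_j$ and $\varphi_j$ by the value of $\varphi_j$ there.

In the second case of (B3), a limit of $h_j$ contradicts lemma \ref{liouville}. In the first case, pass to a limit on one backward cylinder. In the limit $\cE=0$, $\cL h=0$ and $|h|\le\varphi$, with equality at the centre. At that point
\[
(\partial_\tau-\Delta)|h|\ge(\partial_\tau-\Delta)\varphi\ge(2\nu+\tfrac15)|h|.
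\]
On the other hand, $\cL h=0$ and $\partial_\tau\bar g=-2\Ric-6\bar g$ give
\[
(\partial_\tau-\Delta)|h|^2=-2|\nabla h|^2+4\langle\Ro h,h\rangle,
\]
so that $(\partial_\tau-\Delta)|h|\le2\nu|h|$. This is a contradiction.

For surjectivity, cut the right-hand side off so that it vanishes for $\tau\le-n$, and solve with zero initial data. The solution lies in $C^{2,\alpha}_\varphi$, because $\varphi^{-1}\cL\varphi$ has bounded coefficients. Apply the estimate and let $n\to+\infty$.
\end{proof}

\begin{coro}\label{nonlinear}
Suppose in addition that $\varphi_j$ is uniformly bounded, that $h_0\to0$ in $C^{2,\alpha}_1$, and that $\cP(h_0)\to0$ in $C^{0,\alpha}_\varphi$. Then, for $j$ large, there is $h_1$ with $\cP(h_0+h_1)=0$ and $h_1\to0$ in $C^{2,\alpha}_\varphi$.
\end{coro}

\begin{proof}
The map $h_1\mapsto-\cL^{-1}\big(\cP(h_0)+\mathcal N(h_0+h_1)-\mathcal N(h_0)\big)$ is a contraction of a small fixed ball of $C^{2,\alpha}_\varphi$.
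\end{proof}

Now take $(\bar g,X,\varphi)$ from section \ref{cap}, with $\sigma$ fixed, and let $\Phi_\tau$ be the flow of $-X$. We identify a tensor $h$ with the family $\Phi_\tau^*h$, and call such families \textbf{stationary}. The stationary pair $(\bar g,\varphi)$ is a background. Indeed, (B1) follows from (a) and lemma \ref{cuspsol}, and (B3) follows from (c), (d) and \eqref{capbar}. Moreover $\cE=2\Ric+6\bar g-\mathrm L_X\bar g$ tends to $0$ in $C^{0,\alpha}_\varphi$, and vanishes on the cusp.

By uniqueness, $\cL^{-1}$ preserves stationary tensors. So in corollary \ref{nonlinear}, $h_1$ is stationary if $h_0$ is. A stationary solution of $\cP(h)=0$ is smooth, and gives a solution $(g,Y)=(\bar g+h,X+W)$ of \eqref{sol}.

\section{Proof of the main theorem \ref{main}}

\subsection{A soliton with a cusp}

On $\Omega_\infty$ the weight $\varphi$ is unbounded, so corollary \ref{nonlinear} does not apply. We must let the flat metric of the cusp vary. Let $w=\varphi$ outside the cusp, and $w=e^{(2-s)z}$ on the cusp. Then $w\le\varphi$ and $w$ is uniformly bounded.

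Fix a cut-off $\chi_0(z)$ on the cusp, equal to $1$ for $z\le-1$ and to $0$ near $z=0$. For a parallel trace-free symmetric tensor $A$ on $(T^3,\gamma_0)$, put
\[
\hat A=\chi_0e^{2z}A,\qquad\bar g_A=\bar g+\hat A.
\]
The metric $\bar g_A$ is hyperbolic for $z\le-1$. Let $\cP_A$ be the operator $\cP$ with $\bar g_A$ in place of $\bar g$.

\begin{lemma}\label{cusp}
For $j$ large, there are $A_j$ and a stationary $h'_j$ on $\Omega_\infty$ such that $\cP_{A_j}(h_j')=0$ and $|A_j|+\|h_j'\|_{C^{2,\alpha}_w}\to0$.
\end{lemma}

\begin{proof}
Let $F$ be stationary, with $\|F\|_{C^{0,\alpha}_w}\le1$. Proposition \ref{linear} gives $h=\cL^{-1}F$. On the cusp it satisfies $\Delta h+2\Ro h=-F$ and $|h|\le Ce^{-sz}$. All constants below are independent of $j$, because the cusp is.

Let $\bar h$ be the average of $h$ under the translations of $T^3$, and use an invariant orthonormal frame containing $\partial_z$. Split $\bar h$ into its tangential trace-free part, its mixed part, and its components along $\bar g$ and $4dz^2-\bar g$. These satisfy
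\[
y''+3y'-my=O(e^{(2-s)z}),\qquad m=0,\ 4,\ 6,\ 6\quad\text{respectively}.
\]
The negative characteristic roots are at most $-3$, so the corresponding solutions are excluded by $y=O(e^{-sz})$. The other root is $0$ if $m=0$, and is at least $1>2-s$ otherwise. Variation of constants gives $\bar h=e^{2z}A+O(w)$, with $|A|\le C$.

The tensor $h-\bar h$ has zero mean on tori of diameter $O(e^z)$, and $\cL(h-\bar h)=O(w)$. Suppose it is $O(e^{bz})$ with $b\le2-s$. By interior estimates, its derivative obeys the same bound, and so it is $O(e^{(b+1)z})$. Applying this twice, starting from $b=-s$, gives $h-\bar h=O(w)$. By the Schauder estimates,
\[
h=\hat A+h',\qquad|A|+\|h'\|_{C^{2,\alpha}_w}\le C.
\]
Thus $(A,h')\mapsto\cL(\hat A+h')$ has a uniformly bounded linear right inverse on stationary tensors.

The tensor $\hat A$ is trace-free and divergence-free. Hence the derivative of $2\Ric(\bar g_A)+6\bar g_A$ at $A=0$ is $\cL\hat A$. Since $\bar g_A$ is hyperbolic for $z\le-1$ and $w$ is bounded, the map $(A,h')\mapsto\cP_A(h')$ takes a fixed small ball into $C^{0,\alpha}_w$, with uniformly bounded second derivative. Its derivative at the origin is $\cL(\hat A+h')$, and its value there is $\cE$, which tends to $0$. The contraction principle concludes the proof.
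\end{proof}

\subsection{Filling the cusp}

Call a slope $\sigma$ \textbf{good for $j$} if conclusions 1) and 2) of theorem \ref{main} hold for the cone \eqref{cone}. Here $Z=Z_j$ is $U/\partial U$ with a metric $g_Z$, chosen once for each $j$, that equals $g_C$ on $\{0<r\le3\}$.

We will show that all slopes are good for some $j$. If not, there is a bad slope $\sigma_j$ for each $j$. After passing to a subsequence, either $\sigma_j$ is constant, or its length tends to infinity. In both cases we construct on $\Omega_{\sigma_j}$ a stationary background, with uniformly bounded weight, satisfying \eqref{global} and equal on the conical end to the one of section \ref{cap}, up to a constant factor in the weight. We also construct a stationary $h$ with
\begin{equation}\label{exact}
\cP(h)=0,\qquad h\to0\ \text{in }C^{2,\alpha}_1,\qquad\|h\|_{C^{2,\alpha}_\varphi}<+\infty.
\end{equation}
If $\sigma_j$ is constant, this is corollary \ref{nonlinear} with $h_0=0$.

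In the other case, let $2\pi\lambda$ be the length of $\sigma_j$ for $\gamma_0+A_j$. Then $\lambda\to+\infty$. On the cusp put $q=\lambda e^z$, and let $q_0=\lambda^{1/10}$. By \eqref{toral}, the metrics of $B(\gamma_0+A_j,\sigma_j)$ and $\bar g_{A_j}$ differ by $O(q_0^{-3})$ on $\{q_0\le q\le2q_0\}$. We glue them there, using the first for $q\le q_0$ and the second for $q\ge2q_0$. This gives a metric on $\Omega_{\sigma_j}$.

As weight we take $\lambda^{-s}\varphi$. It equals $q^{-s}$ on the cusp, and we extend it by $q^{-s}$. It is uniformly bounded. Since $A_j\to0$ and $q_0\to+\infty$, we obtain a background satisfying \eqref{global}, by \eqref{bh}.

Let $h_0$ be $h'_j$, cut off so that it is unchanged for $q\ge2q_0$ and vanishes for $q\le q_0$. By lemma \ref{cusp}, $\cP(h_0)$ is supported in $\{q_0\le q\le2q_0\}$. Its weighted norm is at most
\[
Cq_0^{s}\big(q_0^{-3}+(q_0/\lambda)^{2-s}\big)=C\big(q_0^{-7/5}+\lambda^{-1/5}\big)\longrightarrow0.
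\]
Corollary \ref{nonlinear} gives \eqref{exact}.

So, for $j$ large, we have a complete solution $(g,Y)=(\bar g+h,X+W)$ of \eqref{sol} on $\Omega_{\sigma_j}$. It satisfies $|K|\le2$, by \eqref{global}. It remains to deduce that $\sigma_j$ is good.

\subsection{Structure at infinity}\label{infinity}

Put $t=e^{6\tau}/6$, $\bar G(t)=e^{6\tau}\Phi_\tau^*\bar g$ and $H(t)=e^{6\tau}\Phi_\tau^*h$. Then $G=\bar G+H$ solves the unnormalized Ricci--DeTurck flow.

Fix an annulus $\{r_1\le r\le r_2\}$, on which $\Phi_\tau$ acts by $r\mapsto e^{-3\tau}r$. There, as $t\to0$, $\bar G-g_C=O(t)$ and $\partial_t\bar G+2\Ric(\bar G)=O(1)$, with all spatial derivatives. By \eqref{exact},
\[
|\nabla^iH|\le Ct^{(s-i)/2}\quad(i\le2),\qquad|\partial_tH|\le Ct^{s/2-1}.
\]
For $t\le0$, set $H=0$ and $\bar G=g_C$. Then $H$ is a $W^{2,1}_2$ solution, across $t=0$, of
\[
\partial_tH-G^{ab}\nabla_a\nabla_bH=\Theta(x,t,H,\nabla H).
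\]
The leading coefficients are continuous. The function $\Theta$ is smooth in $(x,H,\nabla H)$, with bounds uniform in $t$, and $\nabla H$ is bounded because $s>1$.

Interior $L^p$ estimates, applied to this equation and to its spatial derivatives, bound all spatial derivatives of $H$ on a smaller annulus. The equation then bounds their time derivatives, so $\nabla^iH=O(t)$. Undoing the scaling, we get
\begin{equation}\label{decay}
|\nabla^ih|=O(r^{-2-i})\qquad\text{for all }i\ge0.
\end{equation}
Thus $g$ is asymptotic to the cone \eqref{cone}.

\subsection{The soliton is gradient}

All operations in this subsection refer to $g$. Let $\omega=dY^\flat$. By \eqref{sol}, $\nabla_iY_k=\Ric_{ik}+3g_{ik}+\frac12\omega_{ik}$. Take the divergence of this identity and use the contracted Bianchi identity. With $R$ the scalar curvature, we get $\nabla^k\omega_{ik}=\nabla_iR+2\Ric_{ik}Y^k$. Hence
\begin{equation}\label{grad}
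d(R+|Y|^2)=6Y^\flat+d^*\omega-\iota_Y\omega.
\end{equation}
Applying $d$ gives $dd^*\omega-\mathrm L_Y\omega+6\omega=0$. We expand $\mathrm L_Y\omega$ with the formula for $\nabla Y$, and $dd^*\omega$ with the Weitzenb\"ock formula. The Ricci terms, the constant terms and the terms quadratic in $\omega$ cancel. What remains is
\[
\Delta\omega+\nabla_Y\omega+2\mathcal R\omega=0.
\]

The form $\bar g(X,\cdot)$ is closed, so \eqref{decay} gives $|\omega|=O(r^{-2})=o(\varphi)$ at infinity. If $\omega\ne0$, then $|\omega|/\varphi$ has a positive maximum. For $j$ large, \eqref{global} and \eqref{exact} give $(\Delta+Y)\varphi\le-2\varphi$ and $\mathcal R\le1/2$. At the maximum we therefore have
\[
-|\omega|\le(\Delta+Y)|\omega|\le-2|\omega|,
\]
which is absurd. So $\omega=0$. By \eqref{grad}, $Y=\nabla f$ with $f=(R+|Y|^2)/6$. Hence $6g$ is the EGS required in conclusion 1).

\subsection{Ricci flow on the closed manifold}

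The manifold $M_{\sigma_j}$ is the union of $\Omega_{\sigma_j}\setminus\{r>2\}$ and $Z_j\setminus\{r<1\}$, glued along $\{1\le r\le2\}$. On this annulus we interpolate, with a fixed cut-off in $r$:
\begin{itemize}
\item from $\Phi_\tau^*\bar g$ to $e^{-6\tau}g_Z$, for the metric;
\item from $\Phi_\tau^*\varphi$ to $e^{3s\tau}$, for the weight;
\item from $\Phi_\tau^*h$ to $0$, to define $h_0$.
\end{itemize}
Consider the outer region, made of the annulus and the rest of $Z_j\setminus\{r<1\}$. As $\tau\to-\infty$ with $j$ fixed, the curvature there tends to $0$. The weight is comparable to $e^{3s\tau}$, and $(\Delta-\partial_\tau)\varphi=(-3s+o(1))\varphi$. By \eqref{decay}, both $\cE$ and $\cP(h_0)$ are $O(e^{6\tau})$, with derivatives. This is $o(\varphi)$, since $3s<6$. Outside this region, $\cP(h_0)=0$.

So, if we restrict to $\tau\le\tau_j$ with $\tau_j$ sufficiently negative and translate time, the hypotheses of corollary \ref{nonlinear} hold. Multiplying the resulting solution by $e^{6\tau}=6t$ gives a Ricci--DeTurck flow $G(t)$ on $M_{\sigma_j}$, for small $t>0$, with $|K|\le1/t$.

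The argument of section \ref{infinity} applies on any compact subset of $Z_j\setminus\{o\}$. It shows that $G(t)\to g_Z$ smoothly there. The complement of $Z_j\setminus\{r<\varepsilon\}$ in $M_{\sigma_j}$ is uniformly bi-Lipschitz to a rescaled compact piece of $\bar g$. Its diameter is at most $C(\varepsilon+\sqrt t)$. Hence $G(t)$ also converges to $Z_j$ in the Gromov--Hausdorff sense. Pulling back by the flow of the DeTurck field gives the Ricci flow of conclusion 2).

Thus $\sigma_j$ is good for $j$ large. This contradiction proves theorem \ref{main}.\hfill$\square$

\section{Exotic K3 surfaces}

\textbf{Proof of theorem \ref{exotic}.}
Let $M$ be an elliptic K3 surface with $24$ nodal fibres, and let $\mathcal T$ be a regular fibre. The exterior of $\mathcal T$ is a Lefschetz fibration over a disc. It is obtained from $T^2\times D^2$, which has one $0$-handle, two $1$-handles and one $2$-handle, by attaching $24$ further $2$-handles. Two of these are attached along the standard generators of $\pi_1(T^2)$ and cancel the $1$-handles \cite[Chapter 8]{GoSt}. So theorem \ref{main} applies with $\Gamma$ a point, $N=\mathbb S^3$ and $Z=\mathbb S^4$. Each $E_p$ is one of the manifolds $M_\sigma$. This gives the solitons and the flows.

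For $p$ odd, $E_p$ is simply connected and spin, with Euler characteristic $24$ and signature $-16$. It is therefore homeomorphic to the K3 surface \cite{Fre}, and the punctured manifolds are homeomorphic to one another. Moreover, $E_p$ has exactly $p$ Seiberg--Witten basic classes \cite{FS}.

Suppose that $E_p\setminus\{\mathrm{pt}\}$ and $E_{p'}\setminus\{\mathrm{pt}\}$ are diffeomorphic. The diffeomorphism preserves orientation, since the signature is nonzero. Then $E_p$ minus an open ball embeds in $E_{p'}$. By van Kampen's theorem and the equality of Betti numbers, $E_{p'}$ is the connected sum of $E_p$ and a homotopy sphere. Such a sum does not change the Seiberg--Witten invariants \cite{KMT}. Hence $p=p'$.\hfill$\square$

\end{document}
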